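\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\II}{\mathcal{I}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\title{On the uniqueness of vortex filaments past a corner}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask whether a vortex filament with a corner determines its evolution under the binormal flow, in the weak formulation of Jerrard and Smets. We prove that it does not. A corner of any angle can radiate a cloud of vortex rings, and this gives uncountably many exact weak solutions of constant length from every simple polygon, and from the corner formed by the selfsimilar solutions. On the other hand, we prove that a weak solution which remains a closed chord-arc curve conserves its length and is unique, with no assumption on its curvature.
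\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is about the uniqueness of rough solutions of the binormal flow
\begin{equation}\label{binormal}
\chi_t=\chi_x\land\chi_{xx},
\end{equation}
the model of Da Rios for a thin vortex tube around a curve $\chi(t,\cdot)$ of $\R^3$ parametrized by arclength. Corners are natural singularities for this model. They appear when two vortices reconnect, and the flow also creates them by itself. Indeed, let $G_a$, $a>0$, be the curve of curvature $a$ and torsion $x/2$ whose Frenet frame $(T,n,b)$ at $x=0$ is the canonical basis, with $G_a(0)=(0,0,2a)$. Guti\'errez, Rivas and Vega \cite{GRV} showed that the solution $\chi_a(t,x)=\sqrt t\,G_a(x/\sqrt t)$ tends as $t\to0$ to two half-lines, $\chi_a(0,x)=A^\pm x$ for $\pm x\geq0$. Their angle $\theta$ is given by $\sin(\theta/2)=e^{-\pi a^2/2}$, so that every corner occurs.

Banica and Vega proved in \cite{BV1} that the corner persists under a class of small perturbations. They later continued such solutions past the singular time \cite{BV2}, and constructed evolutions of infinite polygonal lines \cite{BV3}; see also \cite{BLTV}, the work of de la Hoz and Vega on regular polygons \cite{HV}, and the survey \cite{DMV}. In these constructions uniqueness holds among solutions whose Hasimoto transform has a prescribed form. Whether the singular curve itself determines what happens next is a different question, and to ask it one needs an equation that makes sense at a corner.

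Such an equation was found by Jerrard \cite{Je}. Let $\Gamma$ be a countable family of oriented closed Lipschitz curves, with unit tangent $T$ and finite total length $|\Gamma|$. Its current is the functional $X\mapsto\Phi_X(\Gamma)=\int_\Gamma X\cdot T\,ds$. We call $(\Gamma_t)_{0\le t\le t_0}$ a \emph{weak solution} if $|\Gamma_t|$ is bounded and
\begin{equation}\label{weak}
\Phi_X(\Gamma_t)-\Phi_X(\Gamma_0)=-\int_0^t\int_{\Gamma_\tau}\nabla\curl X:T\otimes T\,ds\,d\tau
\end{equation}
for all $t$ and all $X\in C_c^\infty(\R^3,\R^3)$. We also require that for almost every $t$ there is \emph{no cancellation}: no set of positive length is traversed in two opposite directions. Then \eqref{weak} is an equation for the currents alone, and solutions with the same currents are identified. The definition extends to unbounded curves of locally finite length.

Jerrard and Smets \cite{JS} relaxed this notion by allowing on the right-hand side a varifold of mass at most $|\Gamma_0|$. They call the resulting objects weak binormal curvature flows. Every weak solution with $|\Gamma_t|\le|\Gamma_0|$ that starts from a simple closed curve is one of them.

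\medskip
\noindent{\bf Theorem} (Jerrard--Smets). {\it Every integral 1-current without boundary is the initial datum of a global weak binormal curvature flow. A smooth closed solution of \eqref{binormal} is the only such flow with its initial datum, as long as it has no self-intersection.}
\medskip

They observe that uniqueness fails when two curves touch, and express the belief that their definition eliminates the unrealistic sources of non-uniqueness. They list uniqueness and loss of mass for polygonal data as open questions, and they propose to extend their analysis to the broken lines studied by Banica and Vega. Our first result is that a single corner destroys uniqueness, even without any relaxation and with the length, which is the energy of the model, exactly conserved.

\begin{theorem}\label{nonunique}
Let $\chi_0$ be a simple closed piecewise smooth curve of length $L$, with at least one corner and no cusp. There exist $t_0,c>0$ such that, for every continuous function $\ell$ on $[0,t_0]$ with
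$$\ell(0)=L,\qquad \ell(t)\geq L-c\sqrt t,$$
there are uncountably many weak solutions with $\Gamma_0=\chi_0$ and $|\Gamma_t|=\ell(t)$ for all $t\in[0,t_0]$. For $t>0$ each of them consists of one smooth curve and countably many round circles.

The same holds for the corner $\chi_a(0,\cdot)$, for all $a>0$ and all $t_0>0$. In this case the solutions coincide with the two half-lines outside a fixed ball, and lengths are measured in that ball.
\end{theorem}

One can take $\ell$ constant, or strictly decreasing. The second statement, combined with the reversibility of \eqref{binormal}, shows that the analytic filament which forms the selfsimilar corner has uncountably many conservative continuations.

The proof has two parts. The first is a general flexibility property. Testing \eqref{weak} with quadratic fields shows that a bounded weak solution conserves the linear and angular impulses $\int_\Gamma z\land T\,ds$ and $\int_\Gamma|z|^2\,T\,ds$, where $z$ is the position. There is no other constraint.

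\begin{theorem}\label{hprinciple}
Let $\chi(t)$, $0\le t\le t_0$, be any smooth family of smooth simple closed curves whose linear and angular impulses are constant. Then it can be made into a weak solution by adding countably many round circles, none of which is present at $t=0$ or at $t=t_0$.
\end{theorem}

The circles carry momentum between distant points of the filament, and they are themselves inflated and deflated by smaller circles. Their total length is controlled by a weak norm of the error that $\chi$ makes in \eqref{binormal}. For Theorem \ref{nonunique} this length has to be paid for by the filament, and this is the second part of the proof. We cut off the helical waves emitted by the corner when they reach the distance $N\sqrt t$, and store their momentum in a wave packet of half their frequency. The filament becomes shorter by about $3a^2\sqrt t/N$, while the error only costs $O(N^{-9/8}\sqrt t)$.

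The scheme follows the philosophy of Scheffer, Shnirelman, De Lellis and Sz\'ekelyhidi for the Euler equations \cite{Sch,Shn,DLS}, and the shortened filament plays the role of the subsolution for the vortex sheet in \cite{Sz}. Travelling vortices were used as building blocks for fluid equations in \cite{BCK,NW}. Non-uniqueness for polygonal lines is also asserted in the preprint \cite{BW}. However, the frames used there are defined by an overdetermined system whose compatibility conditions do not hold for the chosen filament function.

\medskip
Our second main result says that uniqueness is restored if the filament stays in one piece and does not approach itself. A simple closed rectifiable curve is \emph{$K$-chord-arc} if the shorter arc between any two of its points is at most $K$ times as long as their distance. Corners and spirals are allowed, and the tangent need not be continuous anywhere. A \emph{chord-arc solution} is a weak solution such that, for some $K$, every $\Gamma_t$ is one $K$-chord-arc curve.

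\begin{theorem}\label{unique}
Every chord-arc solution has constant length. Two chord-arc solutions with the same initial curve coincide.
\end{theorem}

No energy inequality is assumed, and neither solution has to be smooth or a limit of smooth solutions. Thus a single chord-arc filament exhibits no anomalous dissipation of Onsager type, however rough it is. In comparison, the stability estimate of \cite{JS} needs three bounded derivatives of one of the solutions.

The main step is a chain rule. We show that \eqref{weak}, which concerns linear functionals of the current, governs also the nonlinear functionals built from the monodromy of the Lax operator. It follows that the spectrum is conserved, and with it the length. It also follows that Darboux transformations can be applied to weak solutions, and we identify $\Gamma_t$ as a limit of iterated Darboux transforms of $\Gamma_0$. The use of a double Darboux transformation as a time step comes from discrete geometry \cite{Ho,PSW}, and the way we exploit it is modelled on the commuting flows of Killip and Vi\c san \cite{KV}. The recovery of length from a hyperbolic development goes back to Hambly and Lyons \cite{HL}; for recent general results see \cite{Me,Sig}. We prove the version we need.

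The argument also gives stability under approximation.

\begin{corollary}\label{stable}
Let $\gamma^j_t$, $0\le t\le t_0$, be $K$-chord-arc curves contained in a fixed ball. Assume that $\gamma_0^j$ converges uniformly to a chord-arc curve $\gamma_0$ of length $L$, that $\sup_t|\gamma_t^j|\le L+o(1)$, and that for each $X$ and $t$ they satisfy \eqref{weak} up to an error that tends to zero as $j\to\infty$. Then there is a chord-arc solution $\gamma_t$ with datum $\gamma_0$, and for every $t$ suitable constant speed parametrizations of $\gamma_t^j$ converge in $H^1$ to $\gamma_t$.
\end{corollary}

Jerrard and Seis \cite[Theorem 1]{JSe} obtain \eqref{weak} with such errors for Euler flows whose vorticity stays concentrated around curves. Their convergence result \cite[Theorem 2]{JSe} requires a smooth limit. Under a uniform chord-arc condition, Corollary \ref{stable} removes this requirement.

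Finally, the two behaviours occur for the same data.

\begin{corollary}\label{polygon}
A simple closed polygon whose angles satisfy $\prod_j\sin(\theta_j/2)>1-1/e$, for instance a regular polygon with at least $11$ sides, has on some time interval exactly one chord-arc solution, and uncountably many other weak solutions of constant length.
\end{corollary}

\begin{remark}
Theorem \ref{unique} is proved only for closed curves. We do not know whether the solutions of Theorem \ref{nonunique} are limits of Euler or Gross--Pitaevskii flows. They do show that \eqref{weak} and the conservation of energy cannot suffice to identify such a limit past a corner.
\end{remark}

Section \ref{cloudsection} contains the construction of the clouds of rings and the proof of Theorem \ref{hprinciple}. In \S\ref{cornersection} we shorten the selfsimilar solution and prove Theorem \ref{nonunique}. The two statements of Theorem \ref{unique} are proved in \S\ref{lengthsection} and \S\ref{uniquesection}, which are independent of the previous sections. The corollaries are derived in \S\ref{furthersection}.

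\section{Clouds of vortex rings}\label{cloudsection}
We first describe the error made by a moving curve as a force, and introduce the norm in which it is measured. In \S\ref{beams} we produce elementary forces with finitely many rings, and in \S\ref{iteration} we cancel an arbitrary force by iteration.

\subsection{Residuals and forces}
Let $\chi(t)$ be a family of regular curves, smooth in space and $C^1$ in time. Its \emph{residual} is the vector measure
$$\Res_t(V)=\int_{\chi(t)}V\cdot(\chi_t\land T-T_s)\,ds,$$
which does not depend on the parametrization. With $V=\curl X$ we have $\frac d{dt}\Phi_X=\int V\cdot\chi_t\land T\,ds$, and therefore
\begin{equation}\label{forced}
\frac d{dt}\Phi_X(\chi(t))=-\int_{\chi(t)}\nabla V:T\otimes T\,ds+\Res_t(V).
\end{equation}

Fix an open ball $\Omega$. A \emph{force} is a finite vector measure $F$ on $\overline\Omega$, and $|F|$ is its total variation. It is \emph{balanced} if it vanishes on the rigid fields $V(z)=u+\omega\land z$. By \eqref{forced}, a closed curve has balanced residuals exactly when its two impulses are constant.

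Let $e(V)$ be the symmetric part of $\nabla V$. Let $\mathcal V$ be the set of continuous fields on $\overline\Omega$ such that, as distributions in $\Omega$, $\operatorname{div}V=0$ and $-I\le e(V)\le I$. For a balanced force we set
$$\|F\|=\sup_{V\in\mathcal V}F(V).$$
Let $0<\epsilon<1$. By the inequalities of Korn and Morrey in $L^{3/\epsilon}$, on any ball of radius $R$ contained in $\Omega$ an element of $\mathcal V$ is the sum of a rigid field and a field of $C^{1-\epsilon}$ seminorm at most $C_\epsilon R^\epsilon$. In particular $\mathcal V$ is compact in $C(\overline\Omega)$ modulo rigid fields. Hence \emph{weak convergence of balanced forces implies convergence for $\|\cdot\|$}.

\begin{lemma}\label{interp}
Let $F$ be a balanced force supported in a ball of radius $R$ contained in $\Omega$. If $|F|\le M$ and $|F(V)|\le m\|\nabla V\|_\infty$ for all smooth $V$, then $\|F\|\le C_\epsilon\, m^{1-\epsilon}(MR)^\epsilon$.
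\end{lemma}

\begin{proof}
Given $V\in\mathcal V$, subtract the rigid field and extend the rest from the ball to $\R^3$ with a comparable H\"older seminorm. Mollification at scale $\delta$ gives $|F(V)|\le C_\epsilon R^\epsilon(M\delta^{1-\epsilon}+m\delta^{-\epsilon})$. Take $\delta=m/M$.
\end{proof}

For distinct points $x,y\in\Omega$ consider the balanced force
$$S_{x,y}=n\,(\delta_x-\delta_y),\qquad n=\frac{y-x}{|y-x|}.$$
Thanks to incompressibility, positive combinations of these are dense.

\begin{lemma}\label{struts}
Every balanced force $F$ is a limit for $\|\cdot\|$ of finite sums $S=\sum f_iS_{x_i,y_i}$ with $f_i>0$ and $\sum f_i|x_i-y_i|\le2\|F\|$.
\end{lemma}

\begin{proof}
For $V\in\mathcal V$ let $\lambda(V)=\sup S_{x,y}(V)/|x-y|$. Then $e(V)\geq-\lambda(V)I$. Since $e(V)$ has zero trace, also $e(V)\le2\lambda(V)I$, and so $F(V)\le2\|F\|\lambda(V)$. The sums $S$ form a convex set, and $\mathcal V$ modulo rigid fields is convex and compact. By the minimax theorem,
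$$\inf_S\max_{V\in\mathcal V}(F-S)(V)=\max_{V\in\mathcal V}\big(F(V)-2\|F\|\lambda(V)\big)\le0.\qedhere$$
\end{proof}

\subsection{Beams of rings}\label{beams}
We call \emph{ring} a moving circle with a fixed axis, positively oriented around the unit vector $n$ of that axis, with the following properties. Its area $A(t)=\pi r(t)^2$ is continuous, piecewise affine, and positive exactly on a bounded interval. Its centre has the velocity $n/r(t)$ prescribed by \eqref{binormal}. If $e_r$ is the radial unit vector, then $\chi_t=n/r+r'e_r$ and $\chi_t\land T-T_s=r'n$. So the residual of a ring is $A'(t)\,n$ times the uniform probability measure on the circle.

Two rings with the same axis and opposite orientations move in opposite directions, and can coincide at one instant at most. Hence a countable family of rings has cancellations only at countably many times.

We say that a family of forces is \emph{piecewise continuous} if it is weakly continuous, with one-sided limits, outside a finite set of times. These times will be ignored.

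\begin{lemma}\label{beam}
Let $x\ne y$ be in $\Omega$, let $f,\delta>0$, and let $I$ be a compact interval. There is a finite family of rings in $\Omega$, of radii less than $\delta$ and absent outside the interior of $I$, whose total length is at most $4f|x-y|$. Its residual is balanced, piecewise continuous, and satisfies $\|\Res_t-fS_{x,y}\|\le\delta$ on $I$.
\end{lemma}

\begin{proof}
Let $d=|x-y|$, let $J$ be a large integer, and set
$$r=\frac{fd}{\pi(J+3)},\qquad \tau=\frac{\pi r^2}f.$$
At each of the times $0,\tau,\dots,(J-1)\tau$ we launch a ring from $x$ towards $y$, and another one from $y$ towards $x$. The area of each ring grows from zero at the rate $f$ during a time $\tau$, is constant during a time $(J-1)\tau$, and decreases to zero at the rate $f$. In these three stages the ring travels the distances $2\pi r/f$, $(J-1)\pi r/f$ and $2\pi r/f$, whose sum is $d$. The total length is at most $4\pi Jr\le4fd$.

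For $0<t<J\tau$ exactly one ring is growing near each endpoint, and none is shrinking. For $J\tau<t<2J\tau$ exactly one is shrinking near each endpoint, and none is growing. In both cases the residual is $fn$ spread on a circle near $x$, plus $-fn$ spread on a coaxial circle near $y$. It is balanced, and it tends weakly to $fS_{x,y}$ as $J\to\infty$, uniformly in time.

The duration $2J\tau$ of this cycle tends to zero and is proportional to $d^2$. After moving $y$ towards $x$ by $o(1)$ we may assume that it divides $|I|$. We then repeat the cycle throughout $I$.
\end{proof}

\subsection{The iteration: proof of Theorem \ref{hprinciple}}\label{iteration}

\begin{proposition}\label{cloud}
Let $F_t$ be a piecewise continuous family of balanced forces on a compact interval $I$, with $\|F_t\|\le m$. There is a countable family $\Sigma_t$ of rings in $\Omega$, of arbitrarily small radii and absent outside the interior of $I$, which satisfies the integrated form of \eqref{forced} with $\Res_t=-F_t$. Its length is continuous, and $|\Sigma_t|\le16m$.
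\end{proposition}

\begin{proof}
Divide $I$ into finitely many intervals, on each of which $-F_t$ is within $m/6$ of one of its values. Approximate that value within $m/6$ by Lemma \ref{struts}, and apply Lemma \ref{beam} to each term of the sum. We get finitely many rings, of total length at most $8m$, whose residual $\Res^1$ satisfies $\|F_t+\Res_t^1\|\le m/2$.

The family $F+\Res^1$ is again balanced and piecewise continuous, so we can repeat the construction. The $j$-th generation has length at most $16\cdot2^{-j}m$, and $\|F_t+\Res^1_t+\dots+\Res_t^j\|\le2^{-j}m$. The series of the lengths converges uniformly. As $\curl X$ is a multiple of an element of $\mathcal V$, we can pass to the limit in \eqref{forced}.
\end{proof}

Theorem \ref{hprinciple} follows by taking for $F_t$ the residual of $\chi$. Two smooth curves have the same curvature almost everywhere on their intersection, so small enough rings cause no cancellation with $\chi$.

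If instead we take for $F_t$ the residual of a beam, we get a nonzero weak solution made of rings and compactly supported in space and time. We use it to adjust the total length.

\begin{lemma}\label{filler}
Let $g$ and $r_0$ be positive continuous functions on an open interval $I$, with $g$ bounded. There is a weak solution made of rings in $\Omega$, absent for $t\notin I$, which for $t\in I$ has length $g(t)$ and radii less than $r_0(t)$.
\end{lemma}

\begin{proof}
Let $m_0(t)$ be the length of the compactly supported solution. By convergence of Riemann sums there are $\delta,b>0$ such that $b\le\sum_{j\in\mathbb Z}m_0(t-j\delta)\le2b$. Rescaled and translated copies of the solution have lengths $\lambda m_0(t/\lambda^2-j\delta)$. Given a compact interval $I'$ and $h>0$, let $\lambda=h/(bk)$ with $k$ a large integer, and take $k$ times each copy that is present during $I'$. The total length is at least $h$ on $I'$, at most $2h$ everywhere, and zero outside an arbitrarily small neighbourhood of $I'$.

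Now divide $I$ into a locally finite family of compact intervals. Choose them so that they have neighbourhoods, overlapping at most twice, on which $g$ varies by a factor less than $2$. On each take $h=\frac18\inf g$. The resulting solution has a continuous length between $g/16$ and $g/2$. Subtract this length from $g$ and iterate. The union of all the copies satisfies \eqref{weak} by dominated convergence.
\end{proof}

\section{The radiation of rings by a corner}\label{cornersection}
In \S\ref{truncation} we modify $\chi_a$ so that the length saved is much larger than the residual. In \S\ref{balance} we make this residual balanced, and in \S\ref{gluing} we insert the construction at each corner of $\chi_0$. Throughout, $N$ is a large parameter. Constants may depend on $a$ and $\chi_0$, but not on $N$ or $t$ unless this is indicated.

\subsection{The truncation of the selfsimilar solution}\label{truncation}
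We use the following expansions from \cite[Theorem 1]{GRV}, valid as $x\to+\infty$:
$$G_a(x)=A^+\Big(x+\frac{2a^2}x\Big)+O(x^{-2}),\qquad G_a'(x)=A^+-\frac{2a}x\,b(x)+O(x^{-2}).$$
The point $G_a(-x)$ is obtained from $G_a(x)$ by changing the sign of the first coordinate. Moreover \eqref{binormal} gives $G_a=xT+2ab$, so $|G_a|^2=x^2+4a^2$. Double points of $G_a$ can therefore occur only at the zeros of its first coordinate, which are isolated by analyticity.

\begin{lemma}\label{model}
For large $N$ there is a smooth family of curves $\xi(t)$, $t>0$, with finitely many double points, which coincide with $\chi_a(0,\cdot)$ outside the ball of radius $(N+4)\sqrt t$ and have the following properties.
\begin{itemize}
\item[(i)] Their curvature is at most $CN^{1/2}t^{-1/2}$.
\item[(ii)] They are shorter than $\chi_a(0,\cdot)$ by $\big(3a^2N^{-1}+O(N^{-2})\big)\sqrt t$.
\item[(iii)] Their residual satisfies $|\Res_t|\le C$ and, with norms taken on that ball,
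$$|\Res_t(V)|\le CN^{-3/2}\sqrt t\,\|\nabla V\|_\infty+CN^{-3}\|V\|_\infty.$$
\end{itemize}
\end{lemma}

\begin{proof}
We modify the arm $x>0$, and the other arm by reflection. Use coordinates $(z,w)\in\R\times\C$, where $z$ is the component along $A^+$ and $A^+\land$ acts on $w$ as multiplication by $i$. For a moving graph $w(t,z)$ write $\langle w_z\rangle=(1+|w_z|^2)^{1/2}$ and $\Theta_w=w_z/\langle w_z\rangle$. Its residual is $(g,f)\,dz$, where
\begin{equation}\label{gf}
g=\Im(\overline{w_t}\,w_z)-\partial_z\langle w_z\rangle^{-1},\qquad f=-iw_t-\partial_z\Theta_w.
\end{equation}
For large $z$ the curve $G_a$ is the graph of a function $W$ with
$$W=O(z^{-2}),\qquad |W'|=2az^{-1}+O(z^{-2}),\qquad W''=O(1),$$
and its length from $G_a(0)$ to the abscissa $z$ is $z-2a^2/z+O(z^{-2})$. Since $f=0$ for $\sqrt t\,W(z/\sqrt t)$, we have $\Theta_W'=\frac i2(zW'-W)$, that is, $(W/z)'=-2i\Theta_W'/z^2$. We integrate this from infinity and use $\Theta_W=W'+O(z^{-3})$ to get
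\begin{equation}\label{ode}
\frac{iz}2W-\Theta_W=-2z^2\int_z^\infty\frac{\Theta_W(\sigma)}{\sigma^3}\,d\sigma=O(z^{-3}).
\end{equation}

Let $\eta$ be a translate of a fixed smooth function, equal to $1$ for $z\le N$ and to $0$ for $z\geq N+1$. Let $\phi$ be smooth, positive on $(-1,1)$ and zero elsewhere, with $\int\phi^2=1$. Define $k$ and $\beta>0$ by
$$4k=N+2,\qquad \frac{k\beta^2}2=\frac{2a^2}{N^2},$$
so that $\beta=O(N^{-3/2})$. For $z\geq N\sqrt t$ we replace the arm of $\chi_a(t)$ by the graph of
$$w(t,z)=\sqrt t\,\Big(\eta(s)W(s)+\beta\,t^{ik^2}e^{iks}\phi(s-4k)\Big),\qquad s=\frac z{\sqrt t}.$$
The two terms live on adjacent intervals, and $t^{ik^2}$ only rotates the second one around the axis. By scaling it is enough to consider $t=1$.

We have $w_z=O(N^{-1/2})$ and $w_{zz}=O(N^{1/2})$, which gives (i). The excess of length over the straight line is $-2a^2/N$ for $z\le N$, zero on $[N,N+1]$, and $k^2\beta^2/2$ on $[N+1,N+3]$, all up to $O(N^{-2})$. Since $k^2\beta^2/2=a^2/(2N)+O(N^{-2})$, the two arms together give (ii).

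The residual is supported in $[N,N+3]$. After an integration by parts, (iii) follows if $(g,f)$ is bounded and its primitive $P(z)=\int_N^z(g,f)$ satisfies
\begin{equation}\label{primitive}
\sup|P|=O(N^{-3/2}),\qquad P(N+3)=O(N^{-3}).
\end{equation}

On $[N,N+1]$ we have $w=\eta W$ and $2w_t=w-zw_z$. Hence
$$f=(\eta\Theta_W-\Theta_w)'+\eta'\Big(\frac{iz}2W-\Theta_W\Big),\qquad g=\frac12\Im(\overline w\,w_z)-\big(\langle w_z\rangle^{-1}\big)'.$$
Both are bounded. The function $\eta\Theta_W-\Theta_w$ is $O(N^{-2})$ and vanishes at both ends, and $\overline ww_z=O(N^{-3})$. By \eqref{ode} we get $P=O(N^{-2})$ on this interval, and
\begin{equation}\label{absorbed}
P(N+1)=\big(\langle W'(N)\rangle^{-1}-1,\,0\big)+O(N^{-3})=\Big(-\frac{2a^2}{N^2},\,0\Big)+O(N^{-3}).
\end{equation}

On $[N+1,N+3]$ we have $w_t=(\frac12+ik^2)w-\frac z2w_z$. With $y=z-4k$, the terms of order $k^2$ cancel in
$$E:=iw_t+w_{zz}=\beta e^{ikz}\Big(\frac k2y\phi+\phi''+\frac i2(\phi-y\phi')\Big).$$
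Now \eqref{gf} can be written
$$f=-E+(w_z-\Theta_w)',\qquad g=\Re(\overline{w_z}E)+\Big(1-\frac12|w_z|^2-\langle w_z\rangle^{-1}\Big)',$$
and again both are bounded. The two differentiated expressions are $O(N^{-3/2})$ and vanish at both ends. Because of the factor $e^{ikz}$, the primitive of $E$ is $O(\beta)$ and its integral is $O(N^{-3})$. Finally
$$\Re(\overline{w_z}E)=\beta^2\Big(\frac k2\phi^2+\phi'\phi''\Big)$$
is $O(N^{-2})$, and its integral $k\beta^2/2$ cancels the main term of \eqref{absorbed}. This proves \eqref{primitive}.
\end{proof}

\subsection{The balance of the impulses}\label{balance}
A small net force and torque remain, and we store them in twelve auxiliary circles. In the next lemma $(R,\mu)$ is one of the pairs of functions of time
$$(5N\sqrt t,\ N^{-5/2})\qquad\text{or}\qquad(R_0,\ t),$$
where in the second case $R_0$ is a constant and $t$ is small. We set $\rho=\sqrt{t\mu}$. In both cases $\rho/R$ is small, $\mu R\le C\rho$ and $R\rho\le Ct$.

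\begin{lemma}\label{ballast}
Let $F_t$, $0<t\le t_0$, be weakly continuous forces, supported in balls of $\Omega$ with a fixed centre and radius $R$. Assume that $|F_t|\le C$ and
$$|F_t(V)|\le C\mu\,\big(R\|\nabla V\|_\infty+\|V\|_\infty\big),$$
with norms taken on these balls. Then there are twelve disjoint moving circles in these balls, of radii comparable to $\rho$, whose residual $\Res_t$ is weakly continuous and such that $F_t+\Res_t$ is balanced, with
$$\|F_t+\Res_t\|\le C\rho^{17/18}R^{1/18}.$$
\end{lemma}

\begin{proof}
Take the centre as origin. Choose six points $|\zeta_i|<1/4$ and unit vectors $n_i$ such that the vectors $(n_i,\zeta_i\land n_i)$ form a basis of $\R^6$. Set $\zeta_{i+6}=\zeta_i+n_i/4$ and $n_{i+6}=-n_i$. We may assume that the twelve points are distinct. The $i$-th circle has centre $R\zeta_i$, normal $n_i$ and area $A_i(t)$. By \eqref{forced} and Stokes' formula, the value of its residual on a rigid field is $\frac d{dt}(A_i\,n_i\cdot V(R\zeta_i))$. So we require
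$$\sum_{i=1}^6(A_i-A_{i+6})\,n_i\cdot V(R\zeta_i)=-\int_0^tF_\tau(V)\,d\tau\qquad\text{for all rigid }V.$$
This determines the differences $A_i-A_{i+6}$. They are $O(t\mu)$, and their derivatives are $O(\mu)$. We take $A_{i+6}=C't\mu$ with $C'$ large.

The centres have speed at most $R/t$. Since $\oint T\,ds=0$, the translation of a circle contributes at most $C\rho^2Rt^{-1}\|\nabla V\|_\infty$ to $\Res_t(V)$. Its dilation contributes at most $C\mu\|V\|_\infty$, and its curvature at most $C\rho\|\nabla V\|_\infty$. Also $|\Res_t|\le C$. As $F_t+\Res_t$ vanishes on constants, we may assume $V(0)=0$, and we get $|(F_t+\Res_t)(V)|\le C\rho\|\nabla V\|_\infty$. We conclude by Lemma \ref{interp} with $\epsilon=1/18$.
\end{proof}

\subsection{The construction of the solutions: proof of Theorem \ref{nonunique}}\label{gluing}
Parametrize $\chi_0$ by arclength, and let $x_j$ be its corners. The tangent half-lines at $x_j$ form a curve $\kappa_j(x)$ congruent to $\chi_{a_j}(0,x-x_j)$, for some $a_j>0$. Let $\xi_j$ be the corresponding copy of the curve of Lemma \ref{model}. We take $N\in[N_0,2N_0]$ with $N_0$ large, and then $t_0$ small in terms of $N_0$. Let $\Omega$ be a large ball.

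For $0<t\le t_0$ we define a smooth closed curve $\chi(t)$ in three regions. Where $|x-x_j|\geq4N\sqrt t$ for all $j$, it is
$$\chi^{\rm out}=\chi_0+t\,\chi_0'\land\chi_0''.$$
For $2N\sqrt t\le|x-x_j|\le4N\sqrt t$ it is $\kappa_j+\zeta\big(|x-x_j|/N\sqrt t\big)(\chi^{\rm out}-\kappa_j)$, where $\zeta$ is a fixed smooth function equal to $0$ near $2$ and to $1$ near $4$. The remaining gaps are filled with the curves $\xi_j(t)$.

In the outer region the residual has density $O(t)$, and the speed is $1+O(t)$. In the intermediate regions $\chi^{\rm out}-\kappa_j=O_N(t)$, and its $x$-derivative is $O_N(\sqrt t)$. So there the curvature and the density of the residual are $O_N(1)$, and the speed is $1+O_N(\sqrt t)$. These regions thus contribute at most $O_N(\sqrt t)\le N^{-3}$ to the total variation of the residual. Moreover
$$|\chi(t)|=L-\Big(\frac3N\sum a_j^2+O(N^{-2})\Big)\sqrt t .$$

We apply the first case of Lemma \ref{ballast} to the residual of the inner and intermediate regions of each corner, and the second case to the residual of the outer region. The added circles have total length at most $C(N^{-5/4}\sqrt t+t)$. The total residual $F_t$ is now balanced and weakly continuous, and
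$$\|F_t\|\le CN^{-9/8}\sqrt t+Ct^{17/18}\le C'N^{-9/8}\sqrt t.$$
We cancel it by Proposition \ref{cloud} on each interval $[2^{-i-1}t_0,2^{-i}t_0]$. The resulting family satisfies \eqref{weak} between any two positive times, and its current tends to that of $\chi_0$ as $t\to0$. Its length $\ell_0$ is continuous, and for $t>0$
$$\ell_0(t)\le L-\Big(\frac3N\sum a_j^2-CN^{-9/8}\Big)\sqrt t<L-c\sqrt t,\qquad c=\frac1{N_0}\sum a_j^2,$$
if $N_0$ is large. Lemma \ref{filler}, applied to $g=\ell-\ell_0$ extended a little beyond $t_0$, brings the length to $\ell$.

It remains to exclude cancellations. Since $\chi_0$ is simple and has no cusp, $\chi(t)$ has finitely many double points. Its curvature is at most $CN^{1/2}t^{-1/2}<N_0t^{-1/2}$. The auxiliary circles at the corners are disjoint, and their curvature is comparable to $N^{5/4}t^{-1/2}$, hence larger than $N_0t^{-1/2}$. Those of the outer region are disjoint and have a still larger curvature, comparable to $1/t$. We choose all the rings smaller than these circles. Then only two rings can cancel each other, and this happens at countably many times.

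The same comparison of curvatures shows that if two of these solutions have the same currents, then they have the same filament $\chi(t)$. Different values of $N$ give different filaments, as is seen from the position of the wave packet. So we have uncountably many solutions.

For the datum $\chi_a(0,\cdot)$ we take $\chi=\xi$. There are no intermediate or outer regions, and hence no restriction on $t_0$. \qed

\section{The conservation of length}\label{lengthsection}
In this section $\gamma_t$, for $t$ in a compact interval, are $K$-chord-arc curves of bounded length, parametrized with constant speed on $\R/\mathbb Z$. In view of Corollary \ref{stable} we consider the more general equation
\begin{equation}\label{general}
\Phi_X(\gamma_{t'})-\Phi_X(\gamma_t)=-\int_t^{t'}\int_{\gamma_\tau}\nabla\curl X:S_\tau\,ds\,d\tau,
\end{equation}
where $S_\tau$ is a uniformly bounded field of symmetric matrices on $\gamma_\tau$. The currents are nonzero and continuous in time. Hence the curves stay in a bounded set, their lengths are bounded below, and the parametrizations are uniformly bi-Lipschitz. We shall prove the following.

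\begin{proposition}\label{length}
Under \eqref{general}, the length of $\gamma_t$ and its discriminant, defined below, are constant.
\end{proposition}

We introduce the relevant functionals in \S\ref{observables}, prove the chain rule for them in \S\ref{stress} and \S\ref{chainsection}, and conclude in \S\ref{typesection}.

\subsection{The monodromy and the observables}\label{observables}
For $v\in\R^3$ let $\hat v=\sum v_j\sigma_j$, with $\sigma_j$ the Pauli matrices, so that $\hat u\hat v=u\cdot v+i\,\widehat{u\land v}$. A \emph{loop} is any Lipschitz map $\gamma:\R/\mathbb Z\to\R^3$. For $\lambda\in\C$ define
$$\partial_y\Psi(y,x;\lambda)=\lambda\,\widehat{\gamma'(y)}\,\Psi(y,x;\lambda),\qquad\Psi(x,x;\lambda)=I.$$
The \emph{monodromy} is $M(x;\lambda)=\Psi(x+1,x;\lambda)$, and it satisfies $M_x=\lambda[\widehat{\gamma'},M]$. The \emph{discriminant} is $\Delta(\lambda)=\tr M(x;\lambda)$. Duhamel's formula and an integration by parts give the derivative of $\Psi$ in the direction of a loop $v$:
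\begin{equation}\label{variation}
\delta\Psi(y,x)=\lambda\big(\hat v(y)\Psi(y,x)-\Psi(y,x)\hat v(x)\big)-2i\lambda^2\int_x^y\Psi(y,u)\,\widehat{v\land\gamma'}(u)\,\Psi(u,x)\,du.
\end{equation}

Let $Z(x)$ be the vector formed by $\gamma(x)$ and the jets of some finite order of $M(x;\cdot)$ at finitely many points. An \emph{observable} is a functional
$$\Phi(\gamma)=\oint\omega_{Z(x)}(Z'(x))\,dx,$$
where $\omega$ is a smooth 1-form on the finite dimensional space containing $Z$.

We say that a functional $\Phi$ is \emph{regular} if each loop $\gamma$ carries a periodic Lipschitz field $Y_\gamma(x)$ such that:
\begin{itemize}
\item[(a)] $\Phi(\gamma\circ\varphi)=\Phi(\gamma)$ and $Y_{\gamma\circ\varphi}=Y_\gamma\circ\varphi$ for all Lipschitz maps $\varphi$ of degree one of the circle, monotone or not;
\item[(b)] the derivative of $\Phi$ in the direction $v$ is $\oint Y_\gamma\cdot v\land\gamma'\,dx$;
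\item[(c)] $|Y_\gamma|+|Y_\gamma'|\le C$ and $|Y_{\gamma+v}(x)-Y_\gamma(x)|\le C(|v(x)|+\|v\|_{L^1})$, uniformly for $\gamma$ and $v$ in bounded subsets of $W^{1,\infty}$.
\end{itemize}
Integrating (b) along a segment, we get with the same uniformity
\begin{equation}\label{taylor}
\Phi(\gamma+v)-\Phi(\gamma)=\oint Y_\gamma\cdot v\land\Big(\gamma'+\frac{v'}2\Big)dx+O(\|v\|_{L^2}^2).
\end{equation}
For example, if $X\in C^{1,1}$ then $\Phi_X$ is regular, with $Y_\gamma=\curl X\circ\gamma$ and constants controlled by the norm of $X$.

\begin{lemma}\label{regular}
Observables are regular. So is $\Delta(\lambda)$, with $Y_\gamma(x)\cdot e=-2i\lambda^2\tr(M(x;\lambda)\hat e)$.
\end{lemma}

\begin{proof}
Replacing $\gamma$ by $\gamma\circ\varphi$ changes $\Psi(y,x)$ into $\Psi(\varphi(y),\varphi(x))$. By \eqref{variation}, replacing $\gamma$ by $\gamma+v$ changes $\Psi(y,x)$ and its $\lambda$-derivatives by $O(|v(x)|+|v(y)|+\|v\|_{L^1})$ for $|y-x|\le1$. These two facts and \eqref{variation} give the statement on $\Delta$.

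Next, $Z'=H(Z)\gamma'$ for a smooth matrix function $H$, and by \eqref{variation}
$$\delta Z(x)=H(Z(x))v(x)+\int_x^{x+1}\mathcal G(x,u)\,(v\land\gamma')(u)\,du,$$
where $\mathcal G(x,u)e$ consists of the jets of $-2i\lambda^2\Psi(x+1,u)\hat e\Psi(u,x)$. The derivative of an observable is $\oint d\omega(\delta Z,Z')\,dx$. The expression $d\omega(Hv,H\gamma')$ is antisymmetric in $(v,\gamma')$, so it equals $Y_1(Z)\cdot v\land\gamma'$ with $Y_1$ smooth. Hence (b) holds with
$$Y_\gamma(u)\cdot e=Y_1(Z(u))\cdot e+\int_{u-1}^ud\omega_{Z(x)}\big(\mathcal G(x,u)e,Z'(x)\big)\,dx.$$
The functions $Z$ and $\mathcal G$ are Lipschitz, and (a) and (c) follow from the two facts above. For (c), the term that contains the variation of $Z'$ is first integrated by parts in $x$.
\end{proof}

\subsection{The structure of the stress}\label{stress}
The next lemma is not needed when $S=T\otimes T$.

\begin{lemma}\label{structure}
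For almost every $\tau$ we have $S_\tau=\beta_\tau\,T\otimes T+p_\tau I$ almost everywhere on $\gamma_\tau$, with bounded scalar functions $\beta_\tau$ and $p_\tau$.
\end{lemma}

\begin{proof}
Let $\psi,k\in C_c^\infty(\R^3)$ with $k$ even, let $P$ be a symmetric matrix, and set
$$X_t(z)=\delta\,\psi(z)\int_{\gamma_t}\psi(z')\,k\Big(\frac{z-z'}\delta\Big)PT(z')\,ds(z').$$
A ball of radius $r$ contains at most a length $Cr$ of the curve, so $X_t=O(\delta^2)$ and $\nabla^2X_t=O(1)$. The quantity $\Phi_{X_t}(\gamma_t)=O(\delta^2)$ is a symmetric quadratic form in the current, with a smooth kernel. Applying \eqref{general} in each variable, we get
$$\int_t^{t'}\int_{\gamma_\tau}\nabla\curl X_\tau:S_\tau\,ds\,d\tau=O(\delta^2).$$
At each Lebesgue point of $T$ the dilations of the curve converge to the tangent line. There $\nabla^2X_\tau\to\psi^2H\otimes PT$ as $\delta\to0$, where $H=\int_\R\nabla^2k(sT)\,ds$. The integrand thus tends boundedly to $\psi^2\sum\varepsilon_{ijl}(SH)_{ij}(PT)_l$. Since $t,t',\psi$ and $P$ are arbitrary, $SH$ is symmetric almost everywhere.

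Every symmetric $H$ with $HT=0$ is obtained from some $k$, namely the product of $Hz\cdot z$ and a suitable radial function. Using a countable dense set of functions $k$, we see that almost everywhere $S$ commutes with all these matrices. This is the stated form.
\end{proof}

Since $\curl X$ is divergence free, \eqref{general} becomes
\begin{equation}\label{reduced}
\Phi_X(\gamma_{t'})-\Phi_X(\gamma_t)=-\int_t^{t'}\Lambda_\tau(\curl X\circ\gamma_\tau)\,d\tau,\qquad\Lambda_\tau(Y)=\oint\beta_\tau\,T\cdot Y'\,dx.
\end{equation}
For fixed $\tau$, weak-$*$ convergence of the derivatives shows that
\begin{equation}\label{weakcont}
\Lambda_\tau(Y_j)\to\Lambda_\tau(Y)\quad\text{if $Y_j\to Y$ uniformly with bounded Lipschitz constants.}
\end{equation}
In particular \eqref{reduced} extends to compactly supported $X\in C^{1,1}$.

\subsection{The chain rule}\label{chainsection}

\begin{proposition}\label{chain}
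For every regular functional,
$$\Phi(\gamma_{t'})-\Phi(\gamma_t)=-\int_t^{t'}\Lambda_\tau(Y_{\gamma_\tau})\,d\tau.$$
\end{proposition}

\begin{proof}
Divide $[t,t']$ by points $t_k$ into intervals of small length $h$, and let $d_k(z)$ be the distance from $z$ to $\gamma_{t_k}$.

\emph{Step 1: the quadratic variation vanishes.} We claim that
\begin{equation}\label{quadratic}
d_k\le Ch^{1/3}\ \text{ on $\gamma_\tau$ for }\tau\in[t_k,t_{k+1}],\qquad\lim_{h\to0}\sum_k\int_{\gamma_{t_{k+1}}}d_k^2\,ds=0.
\end{equation}
For every ball of bounded radius $r$ centred on $\gamma_\tau$ there is a smooth $X$ supported in it, with $|\nabla^2X|\le1$ and $\Phi_X(\gamma_\tau)\geq cr^3$. Otherwise, after dilation to $r=1$ and extraction of a subsequence, we would find a chord-arc curve, closed or infinite, which passes through the centre of the ball and has zero current in it. This is impossible for an injective curve.

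Apply this to the ball of centre $z\in\gamma_\tau$ and radius $d_k(z)/10$. Then $\Phi_X(\gamma_{t_k})=0$, and \eqref{reduced} gives $d_k(z)^3\le Ch$. For $\tau=t_{k+1}$, Vitali's lemma gives disjoint balls of this kind, of radii $r_i$, whose fivefold dilates cover $\gamma_{t_{k+1}}\setminus\gamma_{t_k}$. Hence $\int d_k^2\,ds\le C\sum r_i^3$, and after doubling $C$ we may keep only finitely many balls. If $X_k$ is the sum of the corresponding fields, then
$$\sum_k\int_{\gamma_{t_{k+1}}}d_k^2\,ds\le C\sum_k\int_{t_k}^{t_{k+1}}|\Lambda_\tau(\curl X_k\circ\gamma_\tau)|\,d\tau.$$
Here $|\nabla^2X_k|\le1$ and $|\curl X_k|\le Ch^{1/3}$. The right-hand side tends to zero by \eqref{weakcont} and dominated convergence.

\emph{Step 2: common parametrizations.} Write $\gamma=\gamma_{t_k}$. Extend the Lipschitz map $\gamma^{-1}$, with values in the unit circle, to a Lipschitz map from $\R^3$ to $\R^2$, and project it radially. We obtain a map $\pi$ from a neighbourhood of the curve to the circle. The size of the neighbourhood and the Lipschitz constant are uniform. For $\tau\in[t_k,t_{k+1}]$ set $\varphi=\pi\circ\gamma_\tau$. Then
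\begin{equation}\label{common}
\gamma_\tau=\gamma\circ\varphi+v,\qquad|v|\le Cd_k(\gamma_\tau),\qquad|\varphi'|+|v'|\le C.
\end{equation}
For smooth $X$, the number $\Phi_X(\gamma_\tau)$ equals both $\Phi_X(\gamma)+O(h)$ and $\deg\varphi\;\Phi_X(\gamma)+O(h^{1/3})$. Taking the field of Step 1 for a unit ball centred on $\gamma$, we get $\deg\varphi=1$ for small $h$.

\emph{Step 3: a test field tangent to $\Phi$.} We construct $X^k$, bounded in $C^{1,1}$ and compactly supported, such that $\curl X^k\circ\gamma=Y_\gamma$. Let $\gamma_i$ be a coordinate of $\gamma$ of maximal variance, and let $\phi$ be the primitive of $\gamma_i-\oint\gamma_i$ that vanishes at $0$. The $i$-th coordinate of $\oint\phi\gamma'$ is minus that variance, so this vector is bounded away from zero. We can therefore choose a bounded symmetric matrix $P$ such that the matrices
$$A(x)e=\frac12Y_\gamma(x)\land e+\phi(x)Pe$$
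satisfy $\oint A\gamma'=0$. At the point $\gamma(x)$ we prescribe the value $X^k=\int_0^xA\gamma'$ and the gradient $\nabla X^k=A(x)$. Since $A$ is Lipschitz and $\gamma$ is bi-Lipschitz, these data satisfy
$$|\nabla X^k(z')-\nabla X^k(z)|\le C|z'-z|,\qquad|X^k(z')-X^k(z)-\nabla X^k(z)(z'-z)|\le C|z'-z|^2.$$
Whitney's extension theorem \cite[Chapter VI]{St} provides $X^k$. Its curl on the curve is $Y_\gamma$ because $P$ is symmetric.

\emph{Step 4: conclusion.} Apply \eqref{taylor} to $\Phi$ and to $\Phi_{X^k}$, with the decomposition \eqref{common} at $\tau=t_{k+1}$. By (a) and Step 3 the main terms agree. Hence, by \eqref{reduced},
$$\Phi(\gamma_{t_{k+1}})-\Phi(\gamma_{t_k})=-\int_{t_k}^{t_{k+1}}\Lambda_\tau(\curl X^k\circ\gamma_\tau)\,d\tau+O\Big(\int_{\gamma_{t_{k+1}}}d_k^2\,ds\Big).$$
By (a), (c) and \eqref{common}, both $\curl X^k\circ\gamma_\tau$ and $Y_{\gamma_\tau}$ equal $Y_\gamma\circ\varphi+O(h^{1/3})$. We sum over $k$ and let $h\to0$, using \eqref{quadratic}, \eqref{weakcont} and dominated convergence.
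\end{proof}

\subsection{The length as a spectral invariant: proof of Proposition \ref{length}}\label{typesection}
For $\Phi=\Delta(\lambda)$ we have $T\cdot Y_\gamma'=-2i\lambda^3\tr([\widehat{\gamma'},M]\hat T)=0$. So the discriminant is conserved, and Proposition \ref{length} follows from the next lemma.

\begin{lemma}\label{type}
Let $\gamma$ be a simple closed curve of length $L$. For almost every $\vartheta\in(-\frac\pi2,\frac\pi2)$,
$$\lim_{r\to\infty}\frac{\log|\Delta(re^{i\vartheta})|}{r\cos\vartheta}=L.$$
\end{lemma}

\begin{proof}
Use the arclength parametrization, of period $L$. The function $u(\lambda)=\log\|\Psi(y,x;\lambda)\|$, with the operator norm, is subharmonic, and $0\le u\le|y-x|\,\Re\lambda$ in the right half-plane. Let $d(x,y)$ be the supremum of $u/\Re\lambda$ there. Letting $\lambda\to0^+$ we see that
\begin{equation}\label{chord}
|\gamma(y)-\gamma(x)|\le d(x,y)\le|y-x|.
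\end{equation}
For such a subharmonic function, the Ahlfors--Heins theorem \cite{AH} states that $u/\Re\lambda$ tends to its supremum at infinity along almost every ray. Since $u/\Re\lambda$ is $1$-Lipschitz in $x$ and in $y$, the exceptional set of rays can be taken independent of $(x,y)$.

Now $2u$ is the distance between the classes of $\Psi(0,x)$ and $\Psi(0,y)$ in the hyperbolic space $SL_2(\C)/SU(2)$. Dividing Gromov's four point inequality by $\Re\lambda$, we find that $d$ is a $0$-hyperbolic pseudometric. It is therefore induced by a path in a real tree. By \eqref{chord} this path is locally injective, so $d$ is additive on short intervals. Using \eqref{chord} on fine partitions, we get $d(x,y)=|y-x|$ on short intervals, and then for all $x,y$, because a local geodesic in a tree is a geodesic.

Thus, along almost every ray, $\log\|M\|\sim L\,\Re\lambda$ and $\log\|M^2\|\sim2L\,\Re\lambda$. The identity $M^2=\Delta M-I$ gives the result.
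\end{proof}

\section{The uniqueness of chord-arc solutions}\label{uniquesection}
Let $\gamma_t$ be a chord-arc solution, with length $L$ and discriminant $\Delta$. Let $\II$ be the set of all closed curves of length $L$ with this discriminant, simple or not. We parametrize them by arclength. For an observable set
$$\LL\Phi(\gamma)=-\oint T\cdot Y_\gamma'\,dx.$$
We call a family of curves of $\II$ \emph{renormalized} if every observable is Lipschitz along it, with $\frac d{dt}\Phi=\LL\Phi$ almost everywhere. By Proposition \ref{chain} with $\beta=1$, the family $\gamma_t$ is renormalized. In \S\ref{darboux} we construct a time step that acts on such families, and in \S\ref{telescope} we show that its iterates converge to the solution.

\subsection{The Darboux transformation}\label{darboux}
Let $1/\alpha=p+iq$ with $p>0$, and let $\gamma$ be a loop whose discriminant at $\alpha$ is not in $[-2,2]$. Then $\psi'=\alpha\widehat{\gamma'}\psi$ has a growing and a decaying Floquet solution. Choose one of them, and let $n(x)$ be the periodic unit vector such that $\hat n\psi=\psi$. It is a smooth function of $M(x;\alpha)$. The Darboux transform of $\gamma$ is
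$$\tilde\gamma=\gamma-p\,n.$$
We recall its classical properties. The matrix
$$D(x;\lambda)=I-\lambda\big(iq+p\,\hat n(x)\big)$$
has determinant $(1-\lambda/\alpha)(1+\lambda/\bar\alpha)$. Its kernels at $\alpha$ and $-\bar\alpha$ are the line of $\psi$ and the orthogonal line. With $U=\lambda\widehat{\gamma'}$, they are parallel for $\partial_x-U$ at these two values of $\lambda$. Hence $D_x+DU$ vanishes on them, and $(D_x+DU)D^{-1}$ has no pole. It is then linear in $\lambda$, and its behaviour at zero and at infinity gives
\begin{equation}\label{gauge}
(D_x+DU)D^{-1}=\lambda\widehat{\tilde\gamma'},\qquad\widehat{\tilde\gamma'}=(iq+p\hat n)\,\widehat{\gamma'}\,(iq+p\hat n)^{-1}.
\end{equation}
So $\tilde\gamma'$ is obtained from $\gamma'$ by a rotation around $n$, and $\tilde M=DMD^{-1}$. In particular, if $\Delta(\alpha)\notin[-2,2]$, the transformation maps $\II$ to itself.

\begin{lemma}\label{commute}
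The Darboux transform of a renormalized family is renormalized.
\end{lemma}

\begin{proof}
Let $\Phi$ be an observable, and set $\tilde\Phi(\gamma)=\Phi(\tilde\gamma)$. The jets of $\tilde M=DMD^{-1}$ are smooth functions of $M(x;\alpha)$ and of jets of $M$, with one more derivative at the zeros of $\det D$. We pull back the form $\omega$, and multiply it by a cutoff in the trace and determinant of $M(x;\alpha)$. This shows that $\tilde\Phi$ coincides with an observable on all loops whose discriminant at $\alpha$ is close to $\Delta(\alpha)$. It remains to prove that, on $\II$,
\begin{equation}\label{LL}
\LL\tilde\Phi(\gamma)=\LL\Phi(\tilde\gamma).
\end{equation}

Let $\chi(t)$ be a smooth family of closed unit speed curves, and put $\mathcal W=\lambda\widehat{\chi_t}-2i\lambda^2\hat T$. The equation $\chi_t\land T=T_x$ is equivalent to $U_t-\mathcal W_x+[U,\mathcal W]=0$, and by (b) it implies $\frac d{dt}\Phi=\LL\Phi$. If it holds, then $M_t=[\mathcal W,M]$, so the kernels of $D$ are also parallel for $\partial_t-\mathcal W$. As in \eqref{gauge} we obtain
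$$(D_t+D\mathcal W)D^{-1}=\lambda\widehat{\tilde\chi_t}-2i\lambda^2\widehat{\tilde T}.$$
The zero curvature equation is gauge invariant, so $\tilde\chi_t\land\tilde T=\tilde T_x$. Since \eqref{binormal} can be solved for smooth closed data, differentiating $\tilde\Phi(\chi)=\Phi(\tilde\chi)$ in time gives \eqref{LL} for smooth immersed loops.

Any $\gamma\in\II$ is a uniform limit of smooth immersed loops whose derivatives converge boundedly and almost everywhere. By \eqref{gauge} their transforms converge to $\tilde\gamma$ in the same sense. By (c) the fields $Y$ converge uniformly, with bounded Lipschitz constants. So both sides of \eqref{LL} pass to the limit.
\end{proof}

Fix $\vartheta\in(0,\pi/2)$ such that the conclusion of Lemma \ref{type} holds for $\gamma_0$ at both $\pm\vartheta$. For small $h>0$ let $\alpha$ be the point of argument $-\vartheta$ for which $pq=h$. Then $p$ and $q$ are comparable to $\sqrt h$. Define $\DD_h:\II\to\II$ as the transformation at $\alpha$ with the growing solution, followed by the transformation at $\bar\alpha$ with the decaying solution. Let $n_1$ and $n_2$ be the corresponding unit vectors.

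\begin{lemma}\label{step}
As $h\to0$, and uniformly for $\gamma\in\II$, we have $\|n_1-T\|_{L^2}+\|n_2+T\|_{L^2}\to0$ and, for each $X\in C_c^\infty$,
$$\Phi_X(\DD_h\gamma)=\Phi_X(\gamma)+h\,\LL\Phi_X(\gamma)+o(h).$$
\end{lemma}

\begin{proof}
The growing solution satisfies $(\log|\psi|)'=\Re\alpha\;T\cdot n_1$, and the logarithm of the modulus of its multiplier is $\log|\Delta(\alpha)|+O(1)$. By Lemma \ref{type},
$$\frac12\|n_1-T\|^2_{L^2}=L-\frac{\log|\Delta(\alpha)|+O(1)}{\Re\alpha}\longrightarrow0.$$
In the same way $\|n_2+T_1\|_{L^2}\to0$, where $T_1$ is the tangent of the intermediate curve. Since $|T_1-n_1|=|T-n_1|$, the first statement follows.

Write $\DD_h\gamma=\gamma+v$, and let $T_2=T+v'$. The product of the two Darboux matrices is
$$Q=\big(I-\lambda(-iq+p\hat n_2)\big)\big(I-\lambda(iq+p\hat n_1)\big)=I+\lambda\hat v+\lambda^2\big(p^2n_1\cdot n_2+q^2-2i\hat m\big),$$
where
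$$v=-p(n_1+n_2),\qquad m=\frac{pq}2(n_1-n_2)+\frac{p^2}2\,n_1\land n_2.$$
Thus $\|v\|^2_{L^2}=o(h)$ and $\|m-hT\|_{L^2}=o(h)$. By \eqref{gauge}, $Q_x=\lambda(\hat T_2Q-Q\hat T)$. The traceless part of the coefficient of $\lambda^2$ gives the exact identity
$$m'=v\land\frac{T+T_2}2.$$
With $V=\curl X$, formula \eqref{taylor} becomes
$$\Phi_X(\gamma+v)-\Phi_X(\gamma)=\oint V(\gamma)\cdot m'\,dx+o(h)=-h\oint T\cdot(V\circ\gamma)'\,dx+o(h).\qedhere$$
\end{proof}

\subsection{The convergence of the iterates: proof of Theorem \ref{unique}}\label{telescope}
The conservation of length is Proposition \ref{length}. For the uniqueness, fix $X\in C_c^\infty$ and let $V=\curl X$. By Lemma \ref{step}, $\LL\Phi_X$ is the uniform limit on $\II$ of the functionals $-\oint n_1\cdot(V\circ\gamma)'\,dx$. Each of them coincides on $\II$ with an observable, whose field $Y_\gamma$ vanishes unless $\gamma$ meets the support of $X$. By (c), each of them is Lipschitz along renormalized families, with a constant independent of the family. Therefore $\LL\Phi_X$ has a modulus of continuity in time that is common to all renormalized families.

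Together with Lemma \ref{step}, this gives
$$\Phi_X(\sigma_{\tau+h})=\Phi_X(\sigma_\tau)+h\,\LL\Phi_X(\sigma_\tau)+o(h)=\Phi_X(\DD_h\sigma_\tau)+o(h),$$
uniformly over all renormalized families $\sigma$ and all times $\tau$. Take $h=t/J$. For $0\le k<J$ we use this at $\tau=kh$ for the family $\sigma=\DD_h^{J-k-1}\gamma$, which is renormalized by Lemma \ref{commute}:
$$\Phi_X\big(\DD_h^{J-k-1}\gamma_{(k+1)h}\big)=\Phi_X\big(\DD_h^{J-k}\gamma_{kh}\big)+o(h).$$
Summing over $k$ we obtain
$$\Phi_X(\gamma_t)=\lim_{J\to\infty}\Phi_X\big(\DD_{t/J}^J\,\gamma_0\big).$$
The right-hand side depends only on $\gamma_0$, and an oriented simple closed curve is determined by its current. \qed

\section{Stability and existence of chord-arc solutions}\label{furthersection}
In both proofs we use that, for constant speed parametrizations, uniform convergence together with convergence of the lengths implies convergence in $H^1$.

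\subsection{Proof of Corollary \ref{stable}}
Let $\nu^j_t$ be the image of the arclength measure of $\gamma^j_t$ under the map $(\gamma^j_t,T)$ into $\R^3\times\mathbb S^2$. Along a subsequence, $\nu_t^j\,dt$ converges weakly to a measure $\nu_t\,dt$. By the approximate equation, the currents of $\gamma^j_t$ then converge for every $t$ to a limit $J_t$, continuous in time. If $J_t\ne0$, every uniform limit point of $\gamma_t^j$ is a $K$-chord-arc curve with current $J_t$. So there is only one such curve $\gamma_t$, up to a shift of the parameter.

Consider an interval $[0,t_1]$ on which $J_t\ne0$. There, for almost every $t$, the spatial marginal of $\nu_t$ is carried by $\gamma_t$ and gives mass at most $Cr$ to balls of radius $r$. It thus has a bounded density with respect to arclength, and \eqref{general} holds with $S$ given by the second moments of $\nu_t$. By Proposition \ref{length}, $|\gamma_t|=L$ on this interval. A limit of $K$-chord-arc curves of length $L$ in a fixed ball has a nonzero current, so by continuity $J_t\ne0$ on all of $[0,t_0]$.

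The lengths therefore converge, and so the curves converge in $H^1$. We can pass to the limit in \eqref{weak}, and $\gamma_t$ is a chord-arc solution. By Theorem \ref{unique} it does not depend on the subsequence. \qed

\subsection{Proof of Corollary \ref{polygon}}
By Theorems \ref{nonunique} and \ref{unique} we only have to construct one chord-arc solution. Let $\chi_0$ be the polygon, $L$ its length, $\Delta$ its discriminant and $T_j$ the directions of its sides. As $r\to+\infty$,
$$e^{-rL}|\Delta(r)|\longrightarrow\Big|\tr\prod_j\frac{I+\hat T_j}2\Big|=\prod_j\sin\frac{\theta_j}2=:\Pi.$$
Let $\gamma$ be any $1$-Lipschitz curve of period $L$ with this discriminant. It has unit speed, because $|\Delta(r)|\le2e^{r|\gamma|}$. For $r=1/\delta$, the Picard series gives
$$\|\Psi(x+\delta,x;r)\|\le e-1+\frac{|\gamma(x+\delta)-\gamma(x)|}\delta,$$
while $|\Delta(r)|\le1+\|M\|\le1+e^{rL-1}\|\Psi(x+\delta,x;r)\|$. Hence
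$$\frac{|\gamma(x+\delta)-\gamma(x)|}\delta\geq e\,\Pi-(e-1)-o(1)\qquad\text{as }\delta\to0,$$
uniformly in $\gamma$ and $x$, and the constant on the right is positive by hypothesis. Since $\chi_0$ is simple, there are $\epsilon,K>0$ such that every such $\gamma$ within uniform distance $\epsilon$ of a shift of $\chi_0$ is $K$-chord-arc.

Let $\chi^j$ be smooth closed solutions of \eqref{binormal} of length $L$, with $\chi^j(0)\to\chi_0$ uniformly. They exist for all times (see \cite{JS}). Their discriminants are constant and tend to $\Delta$, and by \eqref{weak} their currents are equicontinuous in time. If $t_j\to0$, any limit point of $\chi^j(t_j)$ has length at most $L$ and the current of $\chi_0$, so it is a shift of $\chi_0$. Therefore, for some $t_0>0$, all $t\le t_0$ and all large $j$, the curve $\chi^j(t)$ is within $\epsilon$ of a shift of $\chi_0$.

Pass to a subsequence for which the currents converge for every $t\in[0,t_0]$. For each $t$, the limit points of $\chi^j(t)$ are $K$-chord-arc curves of length $L$ with the same current. So, up to shifts, $\chi^j(t)$ converges in $H^1$ to one such curve, and the limit satisfies \eqref{weak}. \qed

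\end{document}
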